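\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ah}{\hat{A}}
\newcommand{\spa}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\numberwithin{proposition}{section}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title[Fundamental Groups and the $\hat A$-Genus at Infinity]{A Virtual Abelianness Theorem for Open Manifolds with Non-negative Ricci Curvature and Non-zero Higher $\hat A$-Genus at Infinity}
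\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an open $n$-manifold with non-negative Ricci curvature whose cross-section at infinity has a non-zero higher $\hat A$-genus of degree $j$. We prove that $\pi_1(M)$ has an abelian subgroup of index at most $C(n)$, and that its rank is at most $j-1$ unless a cylinder finitely covers $M$. Nothing is assumed about sectional curvature, volume, or the growth of any geometric quantity. As a consequence, if $L$ is a closed spin manifold with $\hat A(L)\neq0$ and infinite fundamental group, then $L\times\R^2$ has no complete metric of non-negative Ricci curvature, although it has one of positive scalar curvature. The proof combines Dirac operators with Freiman's theorem on sumsets.
\end{abstract}

\maketitle

\section{Introduction}

By the soul theorem, an open (complete and non-compact) manifold with non-negative sectional curvature is the interior of a compact manifold with boundary, and its fundamental group is virtually abelian. Both statements fail for non-negative Ricci curvature: Sha and Yang \cite{SY} found examples of infinite topological type, and Wei \cite{Wei} realized all finitely generated torsion free nilpotent groups.

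Beginning with Abresch and Gromoll \cite{AG}, finite topological type has been recovered from two kinds of hypotheses, a small excess and a regularity condition on the metric. Huang \cite{Hu} showed that almost maximal local rewinding volume is enough regularity. Such theorems attach to the manifold a closed cross-section $\Sigma$ at infinity. They do not say which $\Sigma$ can occur, or how the topology of $\Sigma$ restricts the manifold that it bounds. This is the question studied here.

For the fundamental group, the best general statement is due to Kapovitch and Wilking.

\begin{theorem}[{\cite[Corollary 4]{KW}}]\label{KW}
If $M$ is an open $n$-manifold with non-negative Ricci curvature, then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$, each of whose finitely generated subgroups has a subnormal series with at most $n$ cyclic factors.
\end{theorem}

One cannot replace ``nilpotent'' by ``abelian''. Besides Wei's examples, there are those of Bru\`e, Naber and Semola \cite{BNS}, which show that even a finite fundamental group need not have an abelian subgroup of index bounded in terms of $n$. Virtual abelianness has been proved under further conditions on the metric, such as a small escape rate \cite{Pan}, or sublinear diameter growth in dimensions below $12$ \cite{NPZ}. The known restrictions of a purely topological nature concern the fundamental group and the first Betti number \cite{An,KW}, the codimension one homology \cite{ShSo}, and the simplicial volume \cite{CMS}.

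On closed spin manifolds, characteristic numbers give further restrictions through scalar curvature. On open manifolds this source is much weaker. For instance, $L\times\R^2$ carries a complete metric of positive scalar curvature for \emph{every} closed $L$ \cite{RS}, and the codimension two index obstruction \cite{GL,HPS} excludes only uniformly positive scalar curvature. We show that index theory at infinity nevertheless obstructs non-negative Ricci curvature, and that it restores the abelian conclusion with a uniform index.

Our hypothesis depends only on the smooth manifold.

\begin{definition}[$\Ah$-essential at infinity]\label{Def}
An oriented non-compact $n$-manifold $M$ is \emph{$\Ah$-essential of degree $j$ at infinity} if there are a compact set $K$, with $M\setminus K$ spin, and classes $f_1,\dots,f_j\in H^1(M\setminus K;\Z)$ such that
\begin{equation}\label{genus}
\spa{\Ah(\Sigma)\cup f_1\cup\dots\cup f_j,[\Sigma]}\neq0 .
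\end{equation}
Here $\Sigma$ is the boundary of a compact smooth domain containing $K$ in its interior.
\end{definition}

The number in (\ref{genus}) is independent of the domain, by Stokes' theorem. It is the $\Ah$-genus of a regular fiber of the map $\Sigma\to T^j$ given by the $f_i$, hence an integer. Since $\Sigma$ bounds, $j\ge1$. If $M$ is the interior of a compact manifold, one may take $\Sigma$ to be its boundary, but we do not assume finite topological type. The rank of an abelian group $\Gamma$ means $\dim_\Q\Gamma\otimes\Q$.

We can now state the main result.

\begin{theorem}\label{Main}
There is a constant $C(n)$ with the following property. Let $M$ be an open $n$-manifold with non-negative Ricci curvature which is $\Ah$-essential of degree $j$ at infinity. Then
\begin{itemize}
\item[(1)] $\pi_1(M)$ has an abelian subgroup of index at most $C(n)$;
\item[(2)] this subgroup has rank at most $j-1$, unless a finite cover of $M$ is isometric to $\R\times N$ with $N$ closed.
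\end{itemize}
\end{theorem}

\begin{remark}\quad
\begin{itemize}
\item[(1)] The rank bound is attained by $T^{j-1}\times\R^2$ and by $K3\times T^{j-1}\times\R^2$. The exception is needed, as $\R\times T^{n-1}$ is $\Ah$-essential of degree $n-1$. Without the hypothesis at infinity, (1) fails by \cite{Wei,BNS}.
\item[(2)] Theorem \ref{Main} complements the finite topological type theorems and does not weaken their hypotheses. We do not assume that $\pi_1(M)$ is finitely generated, and we do not prove that it is.
\end{itemize}
\end{remark}

If $L$ is closed, a cross-section of $L\times\R^2$ is $L\times S^1$. This gives the following.

\begin{corollary}\label{Cor}
Let $L$ be a closed connected spin $(n-2)$-manifold, and suppose that $\spa{\Ah(L)\cup\alpha_1\cup\dots\cup\alpha_k,[L]}\ne0$ for some $k\ge0$ and $\alpha_i\in H^1(L;\Z)$. If $L\times\R^2$ has a complete metric with non-negative Ricci curvature, then $\pi_1(L)$ has an abelian subgroup of index at most $C(n)$ and rank exactly $k$. In particular, if $\Ah(L)\ne0$, then $\pi_1(L)$ is finite.
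\end{corollary}

\begin{remark}
For each $n\ge6$, the manifold
$$\big(K3\,\#\,(S^1\times S^3)\big)\times T^{n-6}\times\R^2$$
therefore has no complete metric with non-negative Ricci curvature. The restrictions listed above do not detect this. The manifold has finite topological type, fundamental group $\Z^{n-5}$, trivial $H_{n-1}$, zero simplicial volume, and a complete metric of positive scalar curvature.
\end{remark}

The closest earlier results are for closed manifolds. Gromov and Gallot \cite{Gr,Ga} bounded the $\Ah$-genus in terms of the diameter and a lower Ricci bound. Chen, Ge and Han \cite{CGH} proved that it vanishes under almost non-negative Ricci curvature if the fundamental group is infinite. We borrow from this circle of ideas the principle that an index multiplies under finite covers, while a Gromov--Gallot bound sees only how many balls are needed to cover.

Two difficulties appear at infinity. A rescaled annulus has only \emph{non-negative} Ricci curvature on a region of bounded width, so there is no small parameter. Moreover, it may be arbitrarily collapsed, so the maps to $S^1$ representing the $f_i$ have uncontrolled gradient. We deal with both by applying Freiman's theorem to the periods of short loops. It yields a basis of cohomology classes, and a finite cover of the annulus, in which those classes have bounded gradient and all the counted short loops are unwrapped. The index estimate on that cover shows that there is no room for short loops in more than $j$ directions, nor for many short commutators. Sets of small doubling were brought into the study of Ricci curvature by Breuillard, Green and Tao \cite{BGT}.

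The paper is arranged as follows. Section 2 contains two packing lemmas and the results we quote. In Section 3 we prove an index estimate on a band and on its finite covers. In Section 4 we construct the adapted classes and derive the main inequality. Section 5 proves Theorem \ref{Main} and Corollary \ref{Cor}.

\section{Preliminary}

We write $C$ for positive constants depending only on $n$, whose values may vary, and $r_p=d(p,\cdot)$. Throughout, $\delta=10^{-3}$. All paths are piecewise smooth.

\subsection{Short Loops}

\begin{lemma}\label{Packing}
Let a group act by isometries on a Riemannian $n$-manifold with $\Ric\ge0$. Suppose that $\overline{B_{2R}(y)}$ is compact and $0<s\le R$. Then $B_R(y)$ contains at most $(4R/s)^n$ points of the orbit of $y$ with mutual distances at least $s$.
\end{lemma}

\begin{proof}
The balls of radius $s/2$ about these points are disjoint, lie in $B_{2R}(y)$, and have the volume of $B_{s/2}(y)$. Apply volume comparison at $y$.
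\end{proof}

For $y\in M$ we identify $\pi_1(M,y)$ with $\pi_1(M,p)$ along a chosen minimal geodesic.

\begin{lemma}\label{Powers}
Let $(M,p)$ be complete with $\Ric\ge0$. For $0<\epsilon<1$ put $N_\epsilon=\lceil(60/\epsilon)^n\rceil$. Suppose that $\gamma\in\pi_1(M,p)$ is represented by a loop of length less than $1/N_\epsilon$. Then for each $y\in B_7(p)$ there is $1\le m\le N_\epsilon$ such that $\gamma^m$ is represented by a loop at $y$ of length less than $\epsilon$.
\end{lemma}

\begin{proof}
Lift the geodesic from $p$ to $y$ to the universal cover, with end point $\tilde y$. The points $\gamma^i\tilde y$, $0\le i\le N_\epsilon$, lie in $B_{15}(\tilde y)$. By Lemma \ref{Packing}, there are $i<i'$ with $d(\gamma^i\tilde y,\gamma^{i'}\tilde y)<\epsilon$. Take $m=i'-i$.
\end{proof}

\subsection{Two Quoted Theorems}

\begin{theorem}[\cite{ShSo}]\label{ShenSormani}
If $M$ is an open $n$-manifold with $\Ric\ge0$, then either $H_{n-1}(M;\Z)=0$, or a cover of $M$ of degree at most two is isometric to $\R\times N$ with $N$ closed.
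\end{theorem}

Freiman's theorem says that a finite subset $S$ of a torsion free abelian group with $|S+S|\le\sigma|S|$ lies in a generalized arithmetic progression of rank at most $C(\sigma)$ and size at most $C(\sigma)|S|$. The progression can be chosen $2$-proper, which means that the equation $g_1+g_2=g_3+g_4$ between its elements holds only if it holds for their coordinates; see \cite[Theorem 1.2]{Bi} or \cite{TV}. Measuring coordinates from those of $0$ gives the form that we use.

\begin{theorem}[Freiman]\label{Freiman}
Let $S\subset\Z^k$ be finite, with $0\in S$ and $|S+S|\le\sigma|S|$. There are $d\le C(\sigma)$, vectors $e_1,\dots,e_d\in\Z^k$, positive integers $L_i$ with $\prod L_i\le C(\sigma)|S|$, and a map $\kappa:S\to\Z^d$ such that
\begin{itemize}
\item[(1)] $g=\sum_i\kappa_i(g)e_i$ and $|\kappa_i(g)|\le L_i$ for all $g\in S$;
\item[(2)] $\kappa(g+g')=\kappa(g)+\kappa(g')$ whenever $g,g',g+g'\in S$.
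\end{itemize}
The constant $C(\sigma)$ does not depend on $k$.
\end{theorem}

\section{An Index Estimate on Bands}

By a \emph{band} we mean a compact spin Riemannian $n$-manifold $V$ with $\Ric\ge0$, not necessarily connected, together with a smooth function $\rho:V\to[2,5]$ such that $|\nabla\rho|\le2$, the numbers $2,\frac72,5$ are regular values, and $\partial V=\rho^{-1}\{2,5\}$. Put
$$\Sigma_V=\rho^{-1}(\tfrac72),\qquad V_0=\rho^{-1}[\tfrac{11}4,\tfrac{17}4].$$

The next estimate is a local version of the Gromov--Gallot bound. We localize the index with a potential of the kind used by Cecchini and Zeidler \cite{Ce,Ze}, and count solutions as in Li \cite{Li}.

\begin{proposition}\label{Index}
Let $V$ be a band, and let $F=(F_1,\dots,F_j):V\to\R^j/\Z^j$ be smooth with $|dF_i|\le1/\delta$, where $1\le j\le n-1$. Then
$$\big|\spa{\Ah(\Sigma_V)\cup dF_1\cup\dots\cup dF_j,[\Sigma_V]}\big|\le C\int_{V_0}\frac{dy}{\vol B_\delta(y)} .$$
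\end{proposition}

\begin{proof}
The left side vanishes unless $n-1-j$ is divisible by $4$. If $n$ is odd, replace $V$ and $F$ by $V\times\R/\Z$ and $F\times\mathrm{id}$. This preserves the left side and changes the right side by a bounded factor. So we may assume that $n$ is even and $j$ is odd.

\emph{The operator.} Fix a smooth map $\pi:\R\times T^j\to S^{j+1}$ of degree one which sends the complement of $(3,4)\times T^j$ to a point $*$. Fix a Hermitian bundle $\xi$ with connection on $S^{j+1}$ whose top Chern character is a generator. Let $E^+$ be the pull-back of $\xi$ by $\pi\circ(\rho,F)$, and let $E^-$ be the trivial bundle with fiber $\xi_*$. The curvature of $E^+$ is bounded by $C$. Outside $\rho^{-1}(3,4)$, we have $E^+=E^-$ as bundles with connection.

Let $X$ be the double of $V$, with any metric that agrees with the given one on $V_1=\rho^{-1}[\frac94,\frac{19}4]$ in the first copy. Extend $E^\pm$ trivially to the rest of $X$. Let $D$ be the Dirac operator on the spinor bundle twisted by $E^+\oplus E^-$, with the product grading. By the Atiyah--Singer theorem,
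\begin{equation}\label{AS}
\ind D=\int_X\Ah(X)\,(\mathrm{ch}\,E^+-\mathrm{ch}\,E^-)=\pm\spa{\Ah(\Sigma_V)\cup dF_1\cup\dots\cup dF_j,[\Sigma_V]} .
\end{equation}
Where $E^+=E^-$, let $\Phi$ be the chirality operator on spinors tensored with the interchange of $E^+$ and $E^-$. It is an odd self-adjoint involution which anticommutes with $D$.

On $V_1$ put $t=\max\{3-\rho,\rho-4\}$, so that $V_0=\{t\le\frac14\}$. For any $H\ge100$ there is a smooth non-decreasing function $\eta$ such that
\begin{itemize}
\item $\eta=0$ near $(-\infty,0]$, $\eta(\frac14)=100$, and $\eta=H$ on $[\frac12,\infty)$;
\item $\eta'\le C$ on $[0,\frac14]$, with $C$ independent of $H$, and $\eta'\le\eta^2/8$ on $[\frac14,\frac12]$.
\end{itemize}
Indeed, the solution of $\eta'=\eta^2/8$ starting from $100$ blows up in time less than $\frac14$. Let $h=\eta(t)$ on $V_1$ and $h=H$ on the rest of $X$. The operator $B=D+h\Phi$ is odd and self-adjoint, and has the same index as $D$. By the Lichnerowicz formula,
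$$B^2=\nabla^*\nabla+\mathcal V,\qquad \mathcal V=\tfrac14\mathrm{Scal}+\mathcal R^{E^+}+h^2+c(\nabla h)\Phi ,$$
where $\mathcal R^{E^+}$ is the twisting curvature term and $c$ is Clifford multiplication.

On $V_0$ we have $\mathcal V\ge-C$. On $V_1\setminus V_0$ we have $\mathrm{Scal}\ge0$, $\mathcal R^{E^+}=0$ and $|\nabla h|\le h^2/4$, so $\mathcal V\ge1$. On $X\setminus V_1$ we have $\mathcal V=\frac14\mathrm{Scal}+H^2\ge1$, once $H$ is chosen large.

\emph{The kernel.} Let $B\psi=0$. Integrating $\spa{B^2\psi,\psi}=0$ gives
\begin{equation}\label{conc}
\|\psi\|_{L^2(X)}^2\le C\int_{V_0}|\psi|^2 .
\end{equation}
Also $\Delta|\psi|^2\ge-C|\psi|^2$ on $X$. For $y\in V_0$ the ball $B_{100\delta}(y)$ lies in $V_1$, where $\Ric\ge0$. The mean value inequality of Li and Schoen \cite{LS}, applied to the subharmonic function $e^{\sqrt C s}|\psi|^2$ on $X\times\R$, gives
$$|\psi(y)|^2\le \frac{C}{\vol B_\delta(y)}\|\psi\|^2_{L^2(X)} .$$
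This bounds the norm of the evaluation map from $\ker B$ to the fiber at $y$, which has dimension at most $C$. So an orthonormal basis $\{\psi_a\}$ of $\ker B$ satisfies $\sum_a|\psi_a(y)|^2\le C/\vol B_\delta(y)$. By (\ref{conc}),
$$|\ind D|\le\dim\ker B\le C\int_{V_0}\sum_a|\psi_a|^2\le C\int_{V_0}\frac{dy}{\vol B_\delta(y)} .$$
Together with (\ref{AS}), this proves the proposition.
\end{proof}

Unwrapping short loops increases the volume of balls, and so improves the estimate. The counting below is that of Anderson \cite{An}.

\begin{lemma}\label{Cover}
Let $A$ be a band, $G$ a finite group, and $V\to A$ a principal $G$-bundle with the lifted band structure. Suppose that for each $y\in A_0$, the loops at $y$ of length less than $\delta/2$ have at least $m$ different holonomies. Then
$$\int_{V_0}\frac{dy}{\vol B_\delta(y)}\le\frac{|G|}{m}\int_{A_0}\frac{dy}{\vol B_{\delta/2}(y)} .$$
\end{lemma}

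\begin{proof}
Let $\hat y\in V_0$ lie over $y$, and let $z\in B_{\delta/2}(y)$. Follow one of the $m$ loops and then a minimal geodesic from $y$ to $z$. The lifts of these paths from $\hat y$ end at $m$ different points of $B_\delta(\hat y)$ over $z$. Hence $\vol B_\delta(\hat y)\ge m\,\vol B_{\delta/2}(y)$. Now integrate.
\end{proof}

\section{Classes Adapted to Short Loops}

In this section $(M,p)$ satisfies the hypotheses of Theorem \ref{Main}, with $K$ and $f_1,\dots,f_j$ as in Definition \ref{Def}. We assume that the metric has been scaled so that $K\subset B_1(p)$. No constant will depend on the scaling.

Choose a smooth function $\rho$ with $|\rho-r_p|\le10^{-2}$ and $|\nabla\rho|\le2$, having $2,\frac72,5$ as regular values. Every component $A$ of $\rho^{-1}[2,5]$ is a band. For $\xi_1,\dots,\xi_j\in H^1(A;\R)$ put
$$\mathbf a(\xi_1,\dots,\xi_j)=\spa{\Ah(\Sigma_A)\cup\xi_1\cup\dots\cup\xi_j,[\Sigma_A]} .$$
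This is an alternating form, which is integer valued on integral classes. By (\ref{genus}), we can fix a component $A$ with
\begin{equation}\label{nonzero}
\mathbf a(f_1,\dots,f_j)\ne0 .
\end{equation}
Let $\{x_a\}$ be a maximal $\delta$-separated subset of $A$, for the distance of $M$, and put $W=\bigcup_aB_\delta(x_a)$. Then $W$ is a connected neighborhood of $A$, and there are at most $C$ points $x_a$. Balls of radius $\frac12$ about points of $W$ are relatively compact in $E=B_7(p)\setminus K$.

\begin{proposition}\label{Adapted}
Let $u:E\to\R^k/\Z^k$ be a smooth map, for any $k$. There are $d\le C$, positive integers $M_1,\dots,M_d$ and classes $\varphi_1,\dots,\varphi_d\in H^1(W;\Z)$ such that
\begin{itemize}
\item[(1)] each class $[du_l]$ restricts on $W$ to an integral combination of the $\varphi_i$;
\item[(2)] $\varphi_i$ is represented by a closed $1$-form $\theta_i$ with $|\theta_i|\le M_i/\delta$;
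\item[(3)] for each $y\in A_0$, the map $\gamma\mapsto(\varphi_i(\gamma)\bmod M_i)_{i\le d}$ takes at least $C^{-1}\prod_iM_i$ values on the loops at $y$ of length less than $\delta/4$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the periods of short paths have small doubling.} For $y\in W$ and $t\le10\delta$, let $P_y(t)\subset\Z^k$ be the set of periods $\int_\gamma du$ of the loops $\gamma$ at $y$ of length less than $t$. Put $s=\delta/4$.

Apply Lemma \ref{Packing} to the abelian cover of $E$ defined by $u$, and take a maximal $s$-separated set of orbit points. It follows that $P_y(10\delta)$ is covered by $C$ translates of $P_y(s)$. If $d(y,z)<2\delta$, then $P_y(6\delta)\subset P_z(10\delta)$. Any two points of $W$ are joined by a chain of at most $C$ such steps. Hence
\begin{equation}\label{translates}
P_y(6\delta)\text{ is covered by $C$ translates of }P_z(s),\qquad\text{for all }y,z\in W .
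\end{equation}

Choose a lift $\hat u_a\in\R^k$ of each $u(x_a)$. For a path $\sigma$ from $x_a$ to $x_b$ in $E$, put
$$g(\sigma)=\hat u_a+\int_\sigma du-\hat u_b\in\Z^k .$$
This is additive under concatenation. Let $S$ be the set of values $g(\sigma)$, over all $a,b$ and all such paths of length less than $3\delta$. Then $0\in S$.

For fixed $a,b$, these values lie in one translate of $P_{x_a}(6\delta)$. So by (\ref{translates}), $S$ is covered by $C$ translates of $P_z(s)$, for any $z\in W$. On the other hand, $P_z(s)\subset S$, as one sees by joining $z$ to a nearby $x_a$. Since $P_z(s)+P_z(s)\subset P_z(2s)$, we obtain
\begin{equation}\label{doubling}
|S+S|\le C|S|,\qquad |S|\le C|P_z(s)|\quad\text{for all }z\in W .
\end{equation}
Let $d,e_i,L_i,\kappa$ be given by Theorem \ref{Freiman}, and put $M_i=2L_i+1$.

\emph{Step 2: the coordinates define cohomology classes.} A \emph{tether} for $z\in W$ is a path of length less than $\delta$ from some $x_a$ to $z$. Given a loop $\gamma$ in $W$, cut it into arcs of length less than $\delta$, and choose a tether for each cut point. Each arc, with the tethers at its two ends, forms a path $\sigma_\nu$ of length less than $3\delta$ between points of the net. Define
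$$\varphi(\gamma)=\sum_\nu\kappa(g(\sigma_\nu))\in\Z^d .$$

Inserting a cut point replaces one $g\in S$ by two elements of $S$ with sum $g$. By Theorem \ref{Freiman}\,(2), this does not change $\varphi(\gamma)$. A tether can be changed by inserting the same cut point again with the new tether, and then deleting the old one. Hence $\varphi(\gamma)$ is independent of all choices.

A homotopy in $W$ can be broken into moves each of which replaces one short arc by a homotopic short arc, and such a move changes no $g(\sigma_\nu)$. Thus $\varphi=(\varphi_1,\dots,\varphi_d)$ is a homomorphism $\pi_1(W)\to\Z^d$. By Theorem \ref{Freiman}\,(1),
$$\int_\gamma du=\sum_\nu g(\sigma_\nu)=\sum_i\varphi_i(\gamma)e_i ,$$
which proves (1).

If $\gamma$ is a loop at $y$ of length less than $s$, then $\varphi(\gamma)=\kappa(\int_\gamma du)$. The map $\kappa$ is injective. It remains so after reduction modulo the $M_i$, because $|\kappa_i|\le L_i$. Now (3) follows from (\ref{doubling}) and $\prod M_i\le C|S|$.

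\emph{Step 3: the representatives.} A loop $\gamma$ of length $\ell$ can be cut into at most $1+\ell/\delta$ arcs as above, so $|\varphi_i(\gamma)|\le L_i(1+\ell/\delta)$. Applying this to large powers of $\gamma$ gives $|\varphi_i(\gamma)|\le L_i\ell/\delta$. On the universal cover of $W$, with its own length metric and a base point $o$, the function
$$w(x)=\inf_{\gamma\in\pi_1(W)}\Big\{\varphi_i(\gamma)+\frac{L_i}{\delta}\,d(\gamma o,x)\Big\}$$
is therefore finite and $L_i/\delta$-Lipschitz. It satisfies $w(\gamma x)=w(x)+\varphi_i(\gamma)$, so it descends to a map $W\to\R/\Z$. Smooth this map, increasing its local Lipschitz constant by a factor of at most $2$, and let $\theta_i$ be the differential. This proves (2).
\end{proof}

From now on we take a map $u$ whose components include representatives of $f_1,\dots,f_j$. For $I=\{i_1<\dots<i_j\}\subset\{1,\dots,d\}$, write $\mathbf a_I=\mathbf a(\varphi_{i_1},\dots,\varphi_{i_j})$. By (\ref{nonzero}) and Proposition \ref{Adapted}\,(1), some $\mathbf a_I$ is non-zero.

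Let $\mathcal H\subset\pi_1(M,p)$ be the image of $\pi_1(B_7(p),p)$. It is generated by loops of length less than $15$, so it is finitely generated. By Theorem \ref{KW} it is virtually nilpotent, hence residually finite.

The following inequality is the heart of the proof.

\begin{proposition}\label{Key}
There is $C_1=C_1(n)\ge1$ such that the following holds. Let $Q$ be a finite quotient of $\mathcal H$. Suppose that at each $y\in A_0$ there are $T$ loops of length less than $\delta/4$ which are null-homologous in $W$ and have different images in $Q$. If $\mathbf a_I\ne0$, then
\begin{equation}\label{key}
T\prod_{i\notin I}M_i\le C_1 .
\end{equation}
In particular, (\ref{key}) always holds with $T=1$.
\end{proposition}

\begin{proof}
Put $G=Q\times\prod_i\Z/M_i$. The quotient $Q$ defines a principal bundle over $B_7(p)$, and $\varphi$ defines one over $W$ with group $\prod_i\Z/M_i$. Let $V\to A$ be the fiber product of their restrictions.

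At $y\in A_0$, choose one loop for each of the values in Proposition \ref{Adapted}\,(3), and compose it with each of the $T$ given loops. The resulting loops have length less than $\delta/2$. Their holonomies are all different: the abelian component determines the first loop, and then the component in $Q$ determines the second. So Lemma \ref{Cover} applies with $m\ge C^{-1}T\prod_iM_i$. By volume comparison, $\vol B_{\delta/2}(y)\ge C^{-1}\vol B_7(p)$ for $y\in A_0$. Hence
$$\int_{V_0}\frac{dy}{\vol B_\delta(y)}\le\frac{C|G|}{T\prod_iM_i} .$$

On $V$ the lift of $\theta_i/M_i$ has integral periods, so it is the differential of a map $F_i:V\to\R/\Z$. By Proposition \ref{Adapted}\,(2), $|dF_i|\le1/\delta$. Since $\Sigma_V\to\Sigma_A$ has degree $|G|$, Proposition \ref{Index} for the maps $F_i$, $i\in I$, gives
$$\frac{|G|\,|\mathbf a_I|}{\prod_{i\in I}M_i}\le\frac{C|G|}{T\prod_iM_i} .$$
As $\mathbf a_I$ is a non-zero integer, (\ref{key}) follows. For the last assertion, take $Q$ trivial and the constant loop.
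\end{proof}

\section{The Fundamental Group}

Let $\Gamma=\pi_1(M,p)$. By scaling the metric down, we can arrange both that $K\subset B_1(p)$ and that any finitely many given elements of $\Gamma$ are represented by loops as short as we wish. The objects of Section 4 are constructed after this scaling.

\subsection{Proof of Theorem \ref{Main} (1)}

Fix an integer $T>C_1$ depending only on $n$, and put
$$\epsilon=\frac{\delta}{8(T+1)},\qquad N=N_\epsilon,\qquad \mathsf D=(TN)!\,.$$
We claim that $a^{\mathsf D}$ and $b^{\mathsf D}$ commute for all $a,b\in\Gamma$.

Suppose not. Scale so that $a$ and $b$ are represented by loops of length less than $1/N$. Then $a,b\in\mathcal H$. Choose a finite quotient $Q$ of $\mathcal H$ into which the finite set
$$\{[a^i,b^l]:1\le i\le TN,\ 1\le l\le N\}$$
injects, where $[x,y]=xyx^{-1}y^{-1}$.

Let $y\in A_0$. By Lemma \ref{Powers} there are loops $\hat a,\hat b$ at $y$, of length less than $\epsilon$, representing $a^m$ and $b^{m'}$ for some $1\le m,m'\le N$. The commutators $[\hat a^i,\hat b]$, $1\le i\le T$, have length less than $\delta/4$ and are null-homologous in $W$.

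These commutators represent different elements of $\Gamma$. Otherwise $a^{lm}$ would commute with $b^{m'}$ for some $1\le l<T$. Since $lm$ and $m'$ divide $\mathsf D$, the elements $a^{\mathsf D}$ and $b^{\mathsf D}$ would then commute. So the commutators have different images in $Q$, and Proposition \ref{Key} gives $T\le C_1$. This contradiction proves the claim.

Thus the subgroup $\Gamma_0$ generated by all $\mathsf D$-th powers is abelian and normal, and $\Gamma/\Gamma_0$ has exponent dividing $\mathsf D$. Let $\mathcal N$ be the nilpotent subgroup in Theorem \ref{KW}. Each finitely generated subgroup of $\mathcal N$ has a subnormal series with at most $n$ cyclic factors, so its image in $\Gamma/\Gamma_0$ has order at most $\mathsf D^n$. The same bound then holds for the image of $\mathcal N$. Hence $[\Gamma:\Gamma_0]\le C\mathsf D^n$. \qed

\subsection{Proof of Theorem \ref{Main} (2)}

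The number in (\ref{genus}) is multiplied by the degree under a finite covering. So by (1) we may assume that $\Gamma$ is abelian. Suppose that no finite cover of $M$ is a cylinder $\R\times N$ with $N$ closed. By Theorem \ref{ShenSormani}, $H_{n-1}(M;\Z)=0$.

Assume for contradiction that $\Gamma$ contains linearly independent elements $\gamma_1,\dots,\gamma_j$. Put $\epsilon=\delta/(2C_1)$, and scale so that each $\gamma_l$ is represented by a loop of length less than $1/N_\epsilon$. Choose $\alpha_1,\dots,\alpha_j\in H^1(M;\Q)$ with $\alpha_l(\gamma_l)\neq0$, and $\alpha_l(\gamma_{l'})=0$ for $l\ne l'$. Since $\mathcal H$ is finitely generated, we may multiply them by a positive integer and assume that they are integral on $B_7(p)$.

Apply Proposition \ref{Adapted} to a map $u$ representing $f_1,\dots,f_j,\alpha_1,\dots,\alpha_j$. On $W$ we can write
$$\alpha_l=\sum_{i=1}^d\lambda_{li}\varphi_i .$$
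Let $J=\{i:M_i>C_1\}$. By Proposition \ref{Key}, every $I$ with $\mathbf a_I\ne0$ contains $J$. In particular, $|J|\le j$.

We claim that the matrix $\Lambda=(\lambda_{li})_{l\le j,\,i\in J}$ has rank $j$. Otherwise some non-trivial combination $\alpha=\sum t_l\alpha_l$ restricts on $W$ to a combination of the $\varphi_i$ with $i\notin J$. Take $l$ with $t_l\ne0$, and take $y\in A_0$. By Lemma \ref{Powers}, a loop $\gamma$ at $y$ of length less than $\epsilon$ represents a non-zero power of $\gamma_l$. Hence $\alpha(\gamma)\ne0$. But for $i\notin J$, Proposition \ref{Adapted}\,(2) gives
$$|\varphi_i(\gamma)|\le C_1\epsilon/\delta<1 ,$$
so the integer $\varphi_i(\gamma)$ vanishes. Then $\alpha(\gamma)=0$, a contradiction.

It follows that $|J|=j$, that $\Lambda$ is invertible, and that $J$ is the only index set with non-zero coefficient $\mathbf a_I$. Therefore
$$\mathbf a(\alpha_1,\dots,\alpha_j)=\det\Lambda\cdot\mathbf a_J\ne0 .$$
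However, $\Ah(\Sigma_A)$ is the restriction of $\Ah(M)$, and the $\alpha_l$ are defined on all of $M$. The closed oriented hypersurface $\Sigma_A$ is null-homologous in $M$. Hence $\mathbf a(\alpha_1,\dots,\alpha_j)=0$, and this contradiction completes the proof. \qed

\subsection{Proof of Corollary \ref{Cor}}

In $M=L\times\R^2$ take $K=L\times\{0\}$ and $\Sigma=L\times S^1$. The classes $\alpha_1,\dots,\alpha_k$, together with the angular class of $\R^2\setminus\{0\}$, show that $M$ is $\Ah$-essential of degree $k+1$ at infinity. Every finite cover of $M$ has one end, so none is a cylinder.

By Theorem \ref{Main}, $\pi_1(L)$ has an abelian subgroup of index at most $C(n)$ and rank at most $k$. The rank is at least $k$, because the $\alpha_i$ have non-zero product and so are linearly independent. When $k=0$ this subgroup is finitely generated of rank zero, so $\pi_1(L)$ is finite. \qed

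\begin{thebibliography}{CMS}

\bibitem[AG]{AG} U. Abresch and D. Gromoll, \emph{On complete manifolds with nonnegative Ricci curvature}, J. Amer. Math. Soc. 3 (1990).

\bibitem[An]{An} M. Anderson, \emph{On the topology of complete manifolds of non-negative Ricci curvature}, Topology 29 (1990).

\bibitem[Bi]{Bi} Y. Bilu, \emph{Structure of sets with small sumset}, Ast\'erisque 258 (1999).

\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, \emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature}, arXiv:2504.09603.

\bibitem[Ce]{Ce} S. Cecchini, \emph{A long neck principle for Riemannian spin manifolds with positive scalar curvature}, Geom. Funct. Anal. 30 (2020).

\bibitem[CGH]{CGH} X. Chen, J. Ge and F. Han, \emph{Almost nonnegative Ricci curvature and new vanishing theorems for genera}, arXiv preprint.

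\bibitem[CMS]{CMS} A. Cucinotta, M. Magnabosco and D. Semola, \emph{New topological restrictions for spaces with nonnegative Ricci curvature}, arXiv:2601.14231.

\bibitem[Ga]{Ga} S. Gallot, \emph{In\'egalit\'es isop\'erim\'etriques, courbure de Ricci et invariants g\'eom\'etriques II}, C. R. Acad. Sci. Paris 296 (1983).

\bibitem[Gr]{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).

\bibitem[HPS]{HPS} B. Hanke, D. Pape and T. Schick, \emph{Codimension two index obstructions to positive scalar curvature}, Ann. Inst. Fourier 65 (2015).

\bibitem[Hu]{Hu} H. Huang, \emph{A finite topological type theorem for open manifolds with non-negative Ricci curvature and almost maximal local rewinding volume}, arXiv preprint, 2022.

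\bibitem[KW]{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[Li]{Li} P. Li, \emph{On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[LS]{LS} P. Li and R. Schoen, \emph{$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. 153 (1984).

\bibitem[NPZ]{NPZ} D. Navarro, J. Pan and X. Zhu, \emph{Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12}, arXiv:2606.27724.

\bibitem[Pan]{Pan} J. Pan, \emph{Nonnegative Ricci curvature and escape rate gap}, J. Reine Angew. Math. 782 (2022).

\bibitem[RS]{RS} J. Rosenberg and S. Stolz, \emph{Manifolds of positive scalar curvature}, in Algebraic Topology and Its Applications, MSRI Publ. 27, Springer, 1994.

\bibitem[SY]{SY} J.-P. Sha and D.-G. Yang, \emph{Examples of manifolds of positive Ricci curvature}, J. Differential Geom. 29 (1989).

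\bibitem[ShSo]{ShSo} Z. Shen and C. Sormani, \emph{The codimension one homology of a complete manifold with nonnegative Ricci curvature}, Amer. J. Math. 123 (2001).

\bibitem[TV]{TV} T. Tao and V. Vu, \emph{John-type theorems for generalized arithmetic progressions and iterated sumsets}, Adv. Math. 219 (2008).

\bibitem[Wei]{Wei} G. Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. 19 (1988).

\bibitem[Ze]{Ze} R. Zeidler, \emph{Band width estimates via the Dirac operator}, J. Differential Geom. 122 (2022).

\end{thebibliography}

\end{document}
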